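\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{corolC}{Corollary C}
\newtheorem*{theoD}{Theorem D}
\theoremstyle{remark}
\newtheorem{rk}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\tm}{\theta_{\mathrm{max}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tY}{\widetilde{\mathcal Y}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\VV}{\mathbb V}
\newcommand{\GG}{\mathbb G}
\newcommand{\DD}{\mathbb D^{\times}}
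\newcommand{\Div}{\mathrm{Div}^1}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\rH}{\mathrm H}
\newcommand{\sH}{\mathsf H}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\rU}{\mathrm U}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}

\title{The theta correspondence in the cohomology of the unitary Rapoport-Zink tower of signature $(1,n-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\parbox{15cm}{\small \textbf{Abstract} : \it We determine the cohomology group of degree $2(n-1)-j$ of the basic unramified unitary Rapoport-Zink space of signature $(1,n-1)$ at infinite level, for all $n\geq 2j+3$, as a representation of two unitary groups and of the Weil group. It is pure. It is the bimodule which composes two theta correspondences through the unitary groups in $j$ variables, cut out by an explicit vanishing condition. In every degree, the same formula gives the pure part of the summand on which the Weil group acts through characters. At hyperspecial level this is the whole cohomology. For the proof, we compactify the tower by a space of Lagrangian subbundles on the Fargues-Fontaine curve, on which a unitary group in $2n$ variables acts, and we establish a Siegel-Weil formula for the cohomology of this space.}
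\end{center}

\tableofcontents
\vspace{1cm}

\noindent\textbf{\textsc{Introduction:}} The cohomology of a Rapoport-Zink tower carries commuting actions of two $p$-adic groups and of a Weil group. The part attached to supercuspidal $L$-parameters is the subject of the Kottwitz conjecture, and it has been studied extensively for unitary groups, see \cite{BMN}, \cite{HKW}, \cite{Han} and \cite{DHKZ}. Much less is known about an individual cohomology group taken as a whole. Boyer \cite{Boy} determined all of them for the Lubin-Tate tower, hence for the Drinfeld tower. For other towers, Chen \cite{Che} computed the group of top degree, and Ito and Mieda \cite{IM} bounded the degrees in which cuspidal representations of $\mathrm{GSp}_4$ occur. The categorical form of the local Langlands correspondence (\cite{FS}, \cite{Zhu}, \cite{HM}) converts the question into a computation of Ext groups between coherent sheaves, which then remains to be done. In the unramified unitary case of signature $(1,n-1)$, Muller \cite{Mul} studied the hyperspecial level by means of the stratification of Vollaard and Wedhorn \cite{VW}. He proved that Frobenius is semisimple and that the cohomology is not admissible. He computed the group of top degree $2(n-1)$, and the next one when $n=3$ or $4$.

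In this paper we consider the same tower at infinite level and for all $n$. We compute a range of its cohomology groups completely, and we find that they are governed by the theta correspondence.

Let $E=\mathbb Q_{p^2}$. Let $V$ and $V'$ be the two non-isomorphic hermitian spaces of dimension $n$ over $E$, in either order, and write $G=\rU(V)$ and $J=\rU(V')$. Let $\cM_\infty$ be the basic unitary Rapoport-Zink space of signature $(1,n-1)$ at infinite level, taken without similitudes (see Section 1.3). It has dimension $n-1$. The groups
$$\rH^i_c(\cM_\infty):=\varinjlim_{K\subset G}\rH^i_c(\cM_\infty/K,\overline{\mathbb Q_\ell})$$
are representations of $G\times J\times W_E$.

Let $\nu$ be the normalized absolute value of $E$, and let $\Xi_j$ be the set of characters of $E^\times$ whose restriction to $\mathbb Q_p^\times$ is the $j$-th power of the quadratic character of $E/\mathbb Q_p$. For a hermitian space $W$ of dimension $j$ and for $\chi\in\Xi_j$, we have a Weil representation $\omega_{V,W,\chi}$ of $G\times\rU(W)$. The coinvariant space
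$$\mathcal R_\chi(W):=\big(\omega_{V,W,\chi^{-1}}\otimes\overline{\omega_{V',W,\chi^{-1}}}\big)_{\rU(W)}$$
is the $G\times J$-module which composes the two theta correspondences through $\rU(W)$. It has a hidden symmetry. Let $\VV:=V\oplus(-V')$ be the non-split hermitian space of dimension $2n$, and let $R_\chi(W):=(\omega_{\VV,W,\chi})_{\rU(W)}$ be the theta lift of the trivial representation to $\rU(\VV)$. Then $\mathcal R_\chi(W)$ is the restriction of $R_\chi(W)$, twisted by the character $\chi^{-1}\circ\det$ of $G$.

Assume that $j<n$. Let $e\in\VV$ be an isotropic vector, and consider the unnormalized Jacquet module of $R_\chi(W)$ for the stabilizer of the line $Ee$. The group $\mathbb Q_p^\times\subset\mathrm{GL}(Ee)$ acts on it through the two characters $\chi\nu^{j/2}$ and $\chi\nu^{n-j/2}$. We define
$$\mathcal R^\circ_\chi(W)\subset\mathcal R_\chi(W)$$
as the space of vectors whose $\chi\nu^{n-j/2}$-component vanishes for every isotropic $e$ lying in $V$ or in $V'$. This condition is empty when $W$ is anisotropic.

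\begin{theoA}
Let $0\leq j<\tm:=\lfloor\frac{n-1}{2}\rfloor$ and let $i=2(n-1)-j$. There is a $G\times J\times W_E$-equivariant isomorphism
$$\rH^i_c(\cM_\infty)\simeq\bigoplus_{\chi\in\Xi_j}\ \bigoplus_{\dim W=j}\mathcal R^\circ_\chi(W)\otimes\chi\nu^{i/2},$$
where $W$ runs over the isomorphism classes of hermitian spaces of dimension $j$. In particular this group is pure of weight $i$, and $W_E$ acts on it semisimply through characters.
\end{theoA}

For instance, if $n\geq5$ then $\rH^{2n-3}_c(\cM_\infty)$ is the direct sum of the representations $\theta_V(\lambda)\otimes\theta_{V'}(\lambda)^\vee\otimes\chi\nu^{n-3/2}$. Here $\chi\in\Xi_1$, $W$ is one of the two hermitian lines, $\lambda$ is a character of $\rU(W)$, and the theta lifts are formed with $\chi^{-1}$. Theorem A may be seen as a $p$-adic counterpart of the theorem of Bergeron, Millson and M{\oe}glin \cite{BMM}, which says that the low degree cohomology of arithmetic ball quotients consists of theta lifts. Their proof rests on the endoscopic classification, which we do not use.

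Some bound on $j$ is needed, since the middle degree contains irreducible representations of $W_E$ of dimension $n$. In the remaining degrees we determine only a part of the cohomology. Let $\rH^i_c(\cM_\infty)^{\mathrm{ab}}$ be the direct summand whose irreducible $W_E$-subquotients are characters.

\begin{theoB}
For all $i$, the weights of $\rH^i_c(\cM_\infty)^{\mathrm{ab}}$ are at most $i$. Its part of weight $i$ is zero if $i<n-1$. If $i=2(n-1)-j$ with $0\leq j\leq n-1$, this part is given by the formula of Theorem A.
\end{theoB}

Combined with \cite{Mul}, this gives the hyperspecial level in all degrees. Let $\chi_0$ be the unramified quadratic character of $E^\times$.

\begin{corolC}
Let $K_0\subset G$ be hyperspecial. For $0\leq j\leq n-1$ we have
$$\rH^{2(n-1)-j}_c(\cM_\infty/K_0)\simeq\bigoplus_{\dim W=j}\mathcal R^\circ_{\chi_0^j}(W)^{K_0},$$
with the geometric Frobenius acting by $(-p)^{2(n-1)-j}$. The other cohomology groups vanish.
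\end{corolC}

The main idea is that the hidden symmetry is geometric. A point of $\cM_\infty$ is a meromorphic isometry between $V\otimes\cO$ and $V'\otimes\cO$ on the Fargues-Fontaine curve, with one pole. Its graph is a Lagrangian subbundle $L\subset\VV\otimes\cO$ of degree $-1$. Letting the pole move, we obtain an open subspace of the proper space $\cY$ of all such Lagrangians, and $\rU(\VV)$ acts on $\cY$. Let $\tY\to\cY$ be the $E^\times$-torsor of isomorphisms $\cO(-1)\simeq\det L$.

\begin{theoD}
For $0\leq j<n$, there is a $\rU(\VV)\times E^\times$-equivariant isomorphism
$$\rH^{2n-j}_c(\tY)\simeq\bigoplus_{\chi\in\Xi_j}\ \bigoplus_{\dim W=j}R_\chi(W)\otimes\chi\nu^{n-j/2}.$$
\end{theoD}

The left-hand side is a stalk of a geometric Siegel Eisenstein series, so that Theorem D is a Siegel-Weil formula on the Fargues-Fontaine curve. We prove it in Section 3, after geometric and representation theoretic preparations in Sections 1 and 2. In Section 4 we remove the boundary of $\cY$ and obtain Theorem B. In Section 5 we compute Jacquet modules of the cohomology, and we show that for $j<\tm$ nothing else occurs.

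Several ideas are borrowed. The passage from $(V,V')$ to $\VV$ is the doubling method of Piatetski-Shapiro and Rallis, and the analogues of $R_\chi(W)$ for the split space were studied by Kudla and Sweet \cite{KS}. Section 3.1 is modelled on the realization of finite Weil representations in the cohomology of hermitian curves \cite{IT}, on Lysenko's theta sheaf \cite{Lys}, and on the Fourier transform of \cite{ALB}. The notion of rank and its relation to the decay of matrix coefficients are due to Howe \cite{How}. The dimension argument in Section 5.2 follows Scholze \cite{Sch15}.\\

\noindent\textbf{\textsc{Notations:}} We fix an odd prime $p$ and a prime $\ell\neq p$. We write $F=\mathbb Q_p$ and $\Lambda=\overline{\mathbb Q_\ell}$, and we fix an isomorphism $\Lambda\simeq\mathbb C$. Representations are smooth. Induction and Jacquet modules are not normalized, and $\pi_H$ denotes the coinvariants of a group $H$. We put $\epsilon:=\chi_0\nu^{1/2}$, so that $\epsilon^2=\nu$. Characters of $E^\times$ are regarded as characters of $W_E$ by sending a geometric Frobenius to the inverse of a uniformizer. Thus $\nu=\Lambda(-1)$, and the geometric Frobenius acts on $\epsilon$ by $-p$. A representation of $E^\times$ is \textbf{pure of weight $w$} if $F^\times$ acts through $\epsilon^w$, and \textbf{mixed} if it has a finite filtration with pure quotients. Its part of weight $w$ is the corresponding generalized eigenspace. Isotropic subspaces are totally isotropic.

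\section{The Rapoport-Zink tower and the space of Lagrangian subbundles}

\subsection{Sheaves and Weil-Deligne representations}

Our spaces are v-sheaves on perfectoid spaces over $\overline{\mathbb F_p}$, as in \cite{FS}. Unless stated otherwise, vector bundles live on the Fargues-Fontaine curve of $E$, and $\Div$ is the space of its divisors of degree $1$. We write $\rH^0(\mathcal E)$ and $\rH^1(\mathcal E)$ for the Banach-Colmez spaces of a bundle $\mathcal E$.

We use the categories of $\Lambda$-sheaves $\mathcal D(S):=\mathcal D_{\mathrm{mot}}(S)\otimes_{\mathcal D_{\mathrm{mot}}(\overline{\mathbb F_p})}\mathcal D(\Lambda)$, obtained from Scholze's Berkovich motives by $\ell$-adic realization. Their advantage is that no $\ell$-adic completion occurs at infinite level. We only need the following properties, for which we refer to \cite{Sch24}, \cite{Sch25} and \cite{HM} Section 4.1.

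\begin{enumerate}[label=(S\arabic*)]
\item They form a six functor formalism, with $\mathcal D(\mathrm{Spd}\,\overline{\mathbb F_p})=\mathcal D(\Lambda)$. We write $\RG_c$ for the $!$-direct image to this base. There are excision triangles for partially proper open subspaces, and all our open subspaces are of this kind. The vanishing of a sheaf can be tested at geometric points. For a smooth partially proper rigid space, the $!$-direct image to the base field is the usual compactly supported $\ell$-adic cohomology. For a tower of finite \'etale covers of such a space, it is the direct limit.
\item If a $p$-adic group $H$ acts trivially on $S$, an $H$-equivariant sheaf is a smooth representation of $H$ in $\mathcal D(S)$. If $H$ is unimodular and $S\to S'$ is an $H$-torsor, a Haar measure identifies $\RG_c(S')$ with the derived coinvariants of $\RG_c(S)$. If $S$ maps to a profinite set, then $\rH^i_c(S)$ is the space of sections of a sheaf whose stalks are the cohomology groups of the fibers.
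\item Let $Q$ be $\mathbb A^1$, or the open disc $\rH^0(\cO(1/h))$, or $\rH^1(\cO(-1/h))=\mathbb A^1/E^h$. Then $\RG(Q)=\Lambda$ and $\RG_c(Q)=\Lambda[-2]$, compatibly with base change. In particular, translations act trivially on $\RG_c(Q)$.
\item The category $\mathcal D(\Div)$ is the derived category of Weil-Deligne representations, ie. of smooth representations $M$ of $W_E$ with a locally nilpotent map $\mathsf N:M\to M(-1)$. The space $\Div$ is proper, and $\RG(\Div,M)=\RG(W_E,[M\xrightarrow{\mathsf N}M(-1)])$ lies in degrees $0$ to $2$.
\end{enumerate}

Groups act on $\RG_c$ by direct image. Since the disc $\rH^0(\cO(1/h))$ is an $E^h$-torsor over $\mathbb A^1$, a scalar $t\in E^\times$ acts on its $\rH^2_c$ by $\nu(t)^h$.

The dimension of an irreducible representation of $W_E$ is determined by any constituent of its restriction to the inertia. Hence a Weil-Deligne representation decomposes as $M=\bigoplus_{r\geq1}M^{(r)}$, where all irreducible subquotients of $M^{(r)}$ have dimension $r$. We put $M^{\mathrm{ab}}:=M^{(1)}$, which is a representation of $E^\times$.

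The punctured disc $\DD:=\rH^0(\cO(1))\setminus\{0\}$ is the $E^\times$-torsor over $\Div$ given by local class field theory, see \cite{FS} II.2. By (S4), we have $E^\times$-equivariant isomorphisms
\begin{equation}\label{disc}
\rH^1_c(\DD,M)=\mathrm{Ker}(\mathsf N\,|\,M^{\mathrm{ab}}),\qquad \rH^2_c(\DD,M)=(M^{\mathrm{ab}}/\mathsf NM^{\mathrm{ab}})\otimes\nu,
\end{equation}
and the other groups vanish.

\subsection{The space $\cY$ of Lagrangian subbundles of degree $-1$}

The curve of $E$ is an \'etale double cover of the curve of $F$, so that hermitian bundles make sense. For an $E$-vector space $A$ we write $A_\cO:=A\otimes\cO$. Over a geometric point, a subsheaf of $A_\cO$ has degree at most $0$, with equality if and only if it is $B_\cO$ for a subspace $B\subset A$. We use this fact constantly.

Let $\VV$ be the non-split hermitian space of dimension $2n\geq2$. Its Witt index is $n-1$. We put $\GG:=\rU(\VV)$.

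\begin{defi}
Let $\cY=\cY_n$ be the moduli space of Lagrangian subbundles $L\subset\VV_\cO$ of degree $-1$. Let $\tY\to\cY$ be the $E^\times$-torsor of isomorphisms $\iota:\cO(-1)\simeq\det L$. We write $L^\dagger:=\VV_\cO/L$, which is the conjugate dual of $L$.
\end{defi}

\begin{lem}\label{proper}
Over a geometric point, an isotropic subsheaf of $\VV_\cO$ of rank $n$ has degree at most $-1$. The space $\cY$ is proper.
\end{lem}

\begin{proof}
A subsheaf of degree $0$ would come from a Lagrangian subspace of $\VV$, and there is none. Now consider a non-zero section of $\bigwedge^n\VV\otimes\cO(1)$ satisfying the Pl\"ucker and isotropy equations. At each geometric point it defines a Lagrangian subbundle $L$ and a non-zero map $\cO(-1)\to\det L$, which is an isomorphism by the first assertion. Thus $\cY$ is closed in $(\rH^0(\bigwedge^n\VV\otimes\cO(1))\setminus\{0\})/E^\times$, which is proper by \cite{FS} II.2.16.
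\end{proof}

For a character $\xi$ of $E^\times$, let $\langle\xi\rangle$ be the associated $\GG$-equivariant local system on $\cY$. We normalize it so that an element $g$ fixing $L$ acts on the stalk by $\xi(\det(g|L))$. Then $\RG_c(\tY,\langle\xi\rangle)=\RG_c(\tY)\otimes\xi^{-1}$, where the twist concerns the action of $E^\times$. The isomorphism $\det L\otimes\det L^\dagger=\det\VV_\cO$ gives a map
\begin{equation}\label{detmap}
c:\tY\to\det\VV\setminus\{0\},\qquad c(gy)=\det(g)c(y),\quad c(ty)=(t/\bar t)c(y)
\end{equation}
for $g\in\GG$ and $t\in E^\times$. In particular, any character $\lambda\circ\det$ of $\GG$, seen as an equivariant sheaf, is of the form $\langle\xi\rangle$.

Let $A\subset\VV$ be isotropic of dimension $r$, and write $\VV=A\oplus\VV_0\oplus A^*$ with $A^*$ isotropic and dual to $A$. The stabilizer of $A$ is $P_A=(\mathrm{GL}(A)\times\rU(\VV_0))N_A$. The unipotent radical $N_A$ is an extension of $\Hom(A^*,\VV_0)$ by a central subgroup $Z_A$. We use the same notations for any hermitian space. If $A=Ee$, we write $e$ in place of $A$ in subscripts, and $m(t)$ denotes the element $t\in\mathrm{GL}(Ee)$.

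The space $\rH^0(L)$ is an isotropic subspace of $\VV$. The closed subspace $\cY_A:=\{A\subset\rH^0(L)\}$ is identified with $\cY_{n-r}$. We also consider the open subspace $\cU_A:=\{A\cap\rH^0(L)=0\}$. Note that $\cY=\cY_e\sqcup\cU_e$.

\begin{lem}\label{reduction}
Let $L\in\cU_A$. Then $L+A_\cO^\perp=\VV_\cO$, and $L_0:=L\cap A_\cO^\perp$ maps isomorphically onto a point of $\cY_{n-r}$, so that $L^\dagger/A_\cO=L_0^\dagger$. Let $u:A^*\to\rH^0(L_0^\dagger)$ be the induced map. Then $L\mapsto(L_0,u)$ makes $\cU_A$ into a $Z_A$-torsor over the space of all such pairs. The group $N_A/Z_A$ acts on $u$ by translations.
\end{lem}

\begin{proof}
Work over a geometric point. Let $I$ be the image of $L$ in $\VV_\cO/A_\cO^\perp$ and let $I'=L\cap A_\cO$. The sheaf $(L\cap A_\cO^\perp)/I'$ is isotropic of rank $n-r$ in $(\VV_0)_\cO$, and it has degree $-1-\deg I-\deg I'\geq-1$. By Lemma \ref{proper}, it is a subbundle of degree $-1$, and $\deg I=\deg I'=0$. Since $\rH^0(I')=0$ we get $I'=0$. Then $I$ has rank $r$ and degree $0$, so it is all of $\VV_\cO/A_\cO^\perp$.

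The Lagrangians which are transverse to $A_\cO^\perp$ and have a given reduction $L_0$ are the sections of a homogeneous space under the group scheme $N_A$, on the curve of $F$. This homogeneous space is a torsor over $\Hom(A^*,L_0^\dagger)$ under the trivial vector bundle attached to $Z_A$. The last assertions follow, since on this curve $\rH^0(\cO)=F$ and $\rH^1(\cO)=0$ as sheaves.
\end{proof}

\subsection{The open subspaces $\cY(V,V')$}

Let $\VV=V\oplus(-V')$ be any orthogonal decomposition, and write $\dim V'-\dim V=2h$. For inductive purposes we allow $h\neq0$. We define an open subspace of $\cY$ by
$$\cY(V,V'):=\{L\,|\,\rH^0(L)\cap V=\rH^0(L)\cap V'=0\},$$
and we denote its preimage in $\tY$ by $\tY(V,V')$. For $L\in\cY(V,V')$, let $C_L$ be the cone of $V_\cO\to L^\dagger$ and let $Q_L:=\rH^0(C_L)=\rH^0(L^\dagger)/V$.

\begin{lem}\label{cone}
At a geometric point, $C_L$ is isomorphic to $\cO(1/h)$ if $h>0$, to a torsion sheaf of length $1$ if $h=0$, and to $\cO(1/h)[1]$ if $h<0$. In particular, $Q_L$ is one of the spaces in (S3).
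\end{lem}

\begin{proof}
Put $L_1=L\cap V_\cO$ and $L_2=L\cap V'_\cO$. The sheaf $L/L_2$ is a subsheaf of full rank of the orthogonal of $L_1$ in $V_\cO$, and this orthogonal has degree $\deg L_1$. Hence $\mathrm{rk}\,L_2-\mathrm{rk}\,L_1=h$ and $\deg L_1+\deg L_2\geq-1$. All slopes of $L_1$ and $L_2$ are negative, because they have no sections. So at most one of them is non-zero, and it is then stable of degree $-1$.

If $h>0$, comparing degrees shows that $L\to V_\cO$ is surjective with kernel $L_2$, and we dualize. If $h<0$, then $L\to V'_\cO$ is surjective by symmetry, so $V_\cO\to L^\dagger$ is surjective with kernel $L_1$. If $h=0$, then $V_\cO\to L^\dagger$ is injective of colength $1$.
\end{proof}

If $h\neq0$, then $C_L$ defines a map from $\cY(V,V')$ to the classifying stack of $D^\times$, where $D=\mathrm{End}(\cO(1/h))$ is a division algebra. If $h=0$, the divisor $x$ of $\det(L\to V_\cO)$ defines a map $\cY(V,V')\to\Div$, and $C_L$ is supported at the conjugate point $\bar x$.

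\begin{notation}
We denote by $\sH(V,V')$ the $!$-direct image of $\Lambda$ along this map, and by $\sH^i(V,V')$ its cohomology. It is a representation of $\rU(V)\times\rU(V')$, with a commuting action of $D^\times$ if $h\neq0$ and of the Weil-Deligne group if $h=0$.
\end{notation}

Assume that $h=0$. A point of $\cY(V,V')$ above $x$ is the graph of a meromorphic isometry from $V_\cO$ to $V'_\cO$, with a simple pole of rank $1$ at $x$ and no other pole. This is a modification of unitary bundles, of the minuscule type attached to the signature $(1,n-1)$. By \cite{SW} Lectures 23 and 24, the geometric fiber of $\cY(V,V')\to\Div$ is the space $\cM_\infty$. Therefore
$$\sH^i(V,V')=\rH^i_c(\cM_\infty),$$
and this fixes our convention for the action of $W_E$. The situation is symmetric in $V$ and $V'$, up to exchanging $x$ and $\bar x$. The Witt indices of $V$ and $V'$ add up to $n-1$, and both are at least $\tm$. Composing $\iota$ with $\det(L\to V_\cO)$ gives
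\begin{equation}\label{product}
\tY(V,V')=\cY(V,V')\times_{\Div}\DD,
\end{equation}
where $g\in G$ acts on $\DD$ by $\det g$ and $J$ acts on it trivially.

\begin{rk}\label{similitudes}
The tower of \cite{RZ} and \cite{Mul} is attached to the similitude groups. Its cocharacter is the product of ours with a central one. At infinite level it maps to $\mathbb Q_p^\times$ by the multiplier, and the fibers are copies of $\cM_\infty$. The two actions of $W_E$ differ by the Lubin-Tate character, acting through the center. If $K_0$ is hyperspecial, then $\cM_\infty/K_0$ is the component $\cM_0^{\mathrm{an}}$ of \cite{Mul}, equipped with the rational Frobenius of loc. cit.
\end{rk}

\section{Weil representations and the rank of a smooth representation}

In this section $V$ is any hermitian space. We fix a non-trivial additive character of $F$, and an element of $E^\times$ of trace zero in order to identify hermitian and skew-hermitian forms. For $W$ of dimension $j$ and $\chi\in\Xi_j$, we denote by $\omega_{V,W,\chi}$ the Weil representation for Kudla's splittings, defined by $\chi$ on $\rU(V)$ and by $\chi_0^{\dim V}$ on $\rU(W)$. We omit $\chi$ when it is $\chi_0^j$, and we write $\omega_{V,a}$ when $W$ is the line $\langle a\rangle$ with $a\in F^\times$. The following facts are standard, see \cite{MVW}, \cite{Kud} and \cite{HKS}.

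\begin{enumerate}[label=(W\arabic*)]
\item The representation $\omega_{V,W,\chi}$ is multiplicative in $V$ and in $(W,\chi)$, and its complex conjugate is $\omega_{-V,W,\chi^{-1}}$. For $W=0$ it is the character $g\mapsto\chi(t)$, where $\det g=t/\bar t$. If $\dim V=2n$, a central element $z\in\rU(V)$ acts like $\chi(z)^n$ times the corresponding central element of $\rU(W)$.
\item If $V=A\oplus V_0\oplus A^*$, there is a mixed model $\omega_{V,W,\chi}=C_c^\infty(\Hom(A,W))\otimes\omega_{V_0,W,\chi}$. The characters $\psi_T$ of $Z_A$ are indexed by the hermitian forms $T$ on $A$, and $Z_A$ acts at a point $x$ through the pullback by $x$ of the form of $W$. If $A=Ee$, then $(m(t)\phi)(x)=\chi\nu^{j/2}(t)\phi(xt)$.
\end{enumerate}

By (W1), the two descriptions of $\mathcal R_\chi(W)$ in the introduction agree.

Let $\pi$ be a representation of $\rU(V)$, and let $T$ be a non-degenerate form on an isotropic subspace $A$ of dimension $r$. By the Stone-von Neumann theorem, we have
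$$\pi_{Z_A,\psi_T}=\omega_{V_0,T}\otimes\FJ_T(\pi)$$
for a representation $\FJ_T(\pi)$ of $\rU(T)\times\rU(V_0)$, the \textbf{Fourier-Jacobi module}. The functor $\FJ_T$ is exact, and $\FJ_{T\oplus T'}=\FJ_{T'}\circ\FJ_T$. We write $\FJ_a$ for $T=\langle a\rangle$. The mixed model gives the next fact, and Kudla's filtration \cite{Kud} gives the one after.

\begin{enumerate}[label=(W\arabic*),start=3]
\item The module $\FJ_T(\omega_{V,W,\chi})$ is zero unless $W\simeq T\oplus W'$. In that case it is the compact induction of $\omega_{V_0,W',\chi\chi_0^r}$ from $\rU(W')$ to $\rU(W)$. In particular $\FJ_T(R_\chi(W))=R_{\chi\chi_0^r}(W')$.
\item The only eigencharacters of $m(F^\times)$ on $R_\chi(W)_{N_e}$ are $\epsilon^j$ and $\epsilon^{2n-j}$. The second one comes from the isotropic lines of $W$.
\end{enumerate}

\begin{defi}
A representation $\pi$ of $\rU(V)$ has \textbf{rank} at most $r$ if $\pi_{Z_A,\psi_T}=0$ for every isotropic $A$ and every form $T$ on $A$ of rank greater than $r$. Equivalently, $\FJ_T(\pi)=0$ for all non-degenerate $T$ of dimension $r+1$. The zero representation has rank $-\infty$.
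\end{defi}

The rank does not increase when passing to a subquotient, or when restricting to the unitary group of a subspace. If $V$ is isotropic, the groups $Z_e$ generate $\mathrm{SU}(V)$. So $\pi$ has rank at most $0$ if and only if $\mathrm{SU}(V)$ acts trivially.

\begin{lem}\label{rankind}
Let $B\subset V$ be isotropic of dimension $b$. Let $\sigma$ be a representation of $\mathrm{GL}(B)\times\rU(B^\perp/B)$, of rank at most $r$ for the second factor. Then $\Ind_{P_B}^{\rU(V)}\sigma$ has rank at most $r+2b$.
\end{lem}

\begin{proof}
The induced representation is the space of sections of a sheaf on the set of conjugates of $B$. Suppose that it has non-zero $(Z_A,\psi_T)$-coinvariants. By the localization principle (\cite{BZ} Section 6), some stalk has non-zero $\psi_T$-coinvariants for its stabilizer in $Z_A$. We may assume that it is the stalk at $B$. The stabilizer contains $Z_{A\cap B^\perp}$, which acts through $\rU(B^\perp/B)$. Hence $T$ has rank at most $r$ on $A\cap B^\perp$, a subspace of codimension at most $b$ in $A$.
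\end{proof}

\begin{lem}\label{exponent}
Let $\pi$ be an irreducible representation of $\rU(V)$, whose rank $r$ is smaller than the Witt index of $V$. Then $\epsilon^r$ is an eigencharacter of $m(F^\times)$ on $\pi_{N_e}$.
\end{lem}

\begin{proof}
Choose $A$ of dimension $r$ and $T$ such that $\sigma:=\FJ_T(\pi)\neq0$. The space $V_0$ is isotropic and $\sigma$ has rank $0$, so $\mathrm{SU}(V_0)$ acts trivially on $\sigma$. Write $\omega=\omega_{V_0,T}$ and $S=\rU(T)\rU(V_0)N_A$. The $\mathrm{GL}(A)$-orbit of $\psi_T$ is open in the dual of $Z_A$. Hence $\pi$ contains the $P_A$-subrepresentation $\pi'=\mathrm{c}\text{-}\Ind_S^{P_A}(\omega\otimes\sigma)$.

A smooth linear form $\tilde v$ on $\pi$ restricts to an element of $\Ind_S^{P_A}(\omega\otimes\sigma)^\vee$, up to a modulus character which is trivial on $\rU(V_0)N_A$. We can choose $\tilde v$ such that $\tilde v(1)\neq0$. Since $\tilde v(1)$ is smooth under $N_A$, it lies in $\overline\omega\otimes\sigma^*$. Let $v\in\pi'$ be the function with value $\phi\otimes s$ on a small open subgroup $K$ of $\mathrm{GL}(A)$, and supported on $SK$. The groups $\mathrm{SU}(V_0)$ and $K$ commute. So for $g\in\mathrm{SU}(V_0)$, the coefficient $\langle gv,\tilde v\rangle$ is a non-zero constant times $\langle g\phi\otimes s,\tilde v(1)\rangle$. We may translate $\tilde v$ by $N_A$, under which $\overline\omega$ is irreducible. It follows that every function $g\mapsto\langle g\phi,\tilde\phi\rangle$ on $\mathrm{SU}(V_0)$, with $\phi\in\omega$ and $\tilde\phi\in\overline\omega$, is the restriction of a matrix coefficient of $\pi$.

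Take an isotropic $e\in V_0$. By (W2), for $t\in F^\times$ close to $0$ we have
$$\langle m(t)\phi,\tilde\phi\rangle=\epsilon^r(t)\Big\langle\phi(0),\int\tilde\phi(x)\,dx\Big\rangle,$$
which is non-zero for suitable $\phi$ and $\tilde\phi$. By Casselman's theorem (\cite{Cas} Section 4), for such $t$ a matrix coefficient of $\pi$ agrees with a coefficient of $m(t)$ acting on $\pi_{N_e}$. The lemma follows.
\end{proof}

\section{The cohomology of the space of Lagrangian subbundles}

We start with $n=1$. Write $\VV=V\oplus(-V')$ as a sum of two lines. Then $\cY_1=\cY(V,V')$ is a $\rU(V')$-torsor over $\Div$. By \eqref{product}, $\tY_1$ is a $\rU(V')$-torsor over the connected space $\DD$, and the map \eqref{detmap} trivializes it. Thus
\begin{equation}\label{n=1}
\tY_1\simeq\DD\times\rU(V'),\qquad\cY_1\simeq\DD/F^\times,
\end{equation}
where $t\in E^\times$ acts on the factor $\rU(V')$ by $t/\bar t$.

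\subsection{The Weil representation in the cohomology of a hermitian curve}

Let $\VV^+:=Ee^+\oplus\VV\oplus Ee^-$ be the sum of $\VV$ and a hyperbolic plane. Lemma \ref{reduction} gives a map
$$f:\mathcal C:=\cU_{e^+}\to\cY_n.$$
It is equivariant for $\GG\ltimes H$, where $H:=N_{e^+}$ is the Heisenberg group of $\VV$. We denote its center by $Z\simeq F$ and its commutator pairing by $\langle\cdot,\cdot\rangle$. The fiber of $f$ at $L$ is the space of sections of the homogeneous space $H_\cO/L$ on the curve of $F$. It is a $Z$-torsor over $\mathcal B:=\rH^0(L^\dagger)$.

By (S2) and the Stone-von Neumann theorem, we may define $\GG$-equivariant sheaves $\cK_a$ and $\cT$ on $\cY_n$ by
$$(f_!\Lambda)_{Z,\psi_a}=\omega_{\VV,a}\otimes\cK_a\quad(a\in F^\times),\qquad\cT:=(f_!\Lambda)_H.$$

\begin{lem}\label{gauss}
The sheaf $\cT$ is locally isomorphic to $\Lambda[-2]$, and $\cK_a^{\otimes2}\simeq\cT$. In particular $\cK_a$ is invertible.
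\end{lem}

\begin{proof}
Choose a decomposition of $\VV$ with $\dim V=\dim V'$. The graph of an isometry between non-degenerate hyperplanes of $V$ and $V'$ is a maximal isotropic subspace, which meets neither $V$ nor $V'$. By Witt's theorem, the $\GG$-translates of $\cY(V,V')$ therefore cover $\cY$. Over $\cY(V,V')$ the quotient $\mathcal B/V$ is a line bundle, so the first assertion follows from (S2) and (S3).

There is $z\in E$ with $z\bar z=-1$, and the automorphism $m(z)$ of $\mathcal C$ shows that $\cK_a\simeq\cK_{-a}$. We have $(\omega_{\VV,a}\otimes\omega_{\VV,-a})_H=\Lambda$. By the K\"unneth formula, $\cK_{-a}\otimes\cK_a$ is thus obtained from the direct image of $\Lambda$ on $(\mathcal C\times_\cY\mathcal C)/Z$ by taking coinvariants for the character $1\otimes\psi_a$ of $\VV\times Z$. Here the quotient is by the diagonal action, $\VV$ acts diagonally, and the last $Z$ acts on the second factor.

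We first take the direct image along the difference map to $\mathcal B$, which is invariant under $\VV\times Z$. Let $v$ be a geometric point of $\mathcal B$. The pairs in $H_\cO/L\times H_\cO/L$ with difference $v$, modulo the diagonal center, form a homogeneous space under the vector group $\VV_\cO\oplus\cO$ on the curve of $F$. By the commutation relation in $H$, it is isomorphic to the bundle
$$\mathcal E_v:=(\VV_\cO\oplus\cO)\big/\{(l,\langle v,l\rangle)\,|\,l\in L\}.$$
So the fiber at $v$ is $\rH^0(\mathcal E_v)$, on which $\VV\times Z$ acts by translations. The bundle $\mathcal E_v$ is a quotient of degree $1$ of a trivial bundle. Hence it is isomorphic to $\cO(1/h)\oplus\cO^k$, and the cohomology of the fiber is $C_c^\infty(F^k)[-2]$. Its coinvariants for $1\otimes\psi_a$ are non-zero only if the projection $\VV_\cO\oplus\cO\to\cO$ factors through $\mathcal E_v$, that is only if $v=0$. The resulting sheaf on $\mathcal B$ is therefore supported on the zero section, where it is $\cT$.
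\end{proof}

Assume that $n\geq2$, and let $e\in\VV$ be isotropic. The map $\cU_e\to\cY_{n-1}$ is the map $f$ attached to $\VV_0$. For $\mathcal F\in\mathcal D(\cY_{n-1})$, the projection formula gives
\begin{equation}\label{projection}
\begin{aligned}
\RG_c(\cU_e,f^*\mathcal F)_{Z_e,\psi_a}&=\omega_{\VV_0,a}\otimes\RG(\cY_{n-1},\mathcal F\otimes\cK_a),\\
\RG_c(\cU_e,f^*\mathcal F)_{N_e}&=\RG(\cY_{n-1},\mathcal F\otimes\cT).
\end{aligned}
\end{equation}
We say that a $\GG$-equivariant sheaf on $\cY_n$ \textbf{reduces to} $\mathcal F$ if its restrictions to $\cY_e$ and to $\cU_e$ are $N_e$-equivariantly isomorphic to $\mathcal F$ and to $f^*\mathcal F$. For instance $\langle\xi\rangle$ reduces to $\langle\xi\rangle$. Indeed, $\det L$ is $\det L_0\otimes Ee$ on $\cY_e$, and it is $\det L_0\otimes(\VV/e^\perp)$ on $\cU_e$.

\begin{lem}\label{Kreduces}
The sheaf $\cK_a$ on $\cY_n$ reduces to the sheaf $\cK_a$ on $\cY_{n-1}$, compatibly with $\rU(\VV_0)$. For $t\in E^\times$, the element $m(t)$ acts on its restriction to $\cY_e$ by $\epsilon(t)^{-1}$.
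\end{lem}

\begin{proof}
We take coinvariants under the subgroup $Ee\subset H$ in the definition of $\cK_a$. In the mixed model, evaluation at $0$ gives $(\omega_{\VV,a})_{Ee}=\omega_{\VV_0,a}$. The group $N_e$ acts on this quotient trivially, and $m(t)$ acts by $\epsilon(t)$.

Let $\mathcal C_0$ be the curve attached to $\VV_0$. Over $\cU_e$ we have $L+e^\perp_\cO=\VV_\cO$. So $Ee$ acts freely on $\mathcal C$, and the quotient is canonically the pullback of $\mathcal C_0$. Over $\cY_e$ we have $e\in L$. So $\mathcal C$ maps to the $E$-line $\VV/e^\perp$, with fiber $\mathcal C_0$ at $0$. An element $x\in Ee$ acts on the fiber at $y$ like the central element $\langle x,y\rangle$. After taking $\psi_a$-coinvariants, the $Ee$-coinvariants are thus given by restriction to the fiber at $0$, on which $m(t)$ acts trivially. On both strata, the identification only involves $e^\perp/Ee$, on which $N_e$ acts trivially.
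\end{proof}

\begin{prop}\label{K}
There are $\GG$-equivariant isomorphisms $\cK_a\simeq\langle\epsilon^{-1}\rangle[-1]$ and $\cT\simeq\langle\nu^{-1}\rangle[-2]$. Moreover $\rH^0(\cY,\Lambda)=\Lambda$.
\end{prop}

\begin{proof}
For $n=1$, the invertible sheaf $\cK_a$ descends to $\cY_1/\rU(V')=\Div$. By (S4) it is a character of $W_E$ placed in some degree, and the degree is $1$ by Lemma \ref{gauss}. By \eqref{product}, we get $\cK_a\simeq\langle\xi_a\rangle[-1]$ for some $\xi_a$, if we forget the action of $\GG$.

We show by induction on $n$ that this isomorphism persists, that $\rH^0(\cY_n,\Lambda)=\Lambda$, and that no $\langle\xi\rangle$ has cohomology in negative degrees. For $n=1$ the last two assertions follow from \eqref{n=1} and (S4). Let $n\geq2$ and let $\mathcal G$ be a sheaf which reduces to some $\langle\xi\rangle$. By the induction hypothesis, the two complexes in \eqref{projection} for $\mathcal F=\langle\xi\rangle$ lie in degrees $\geq1$ and $\geq2$ respectively. The first bound shows that for $i\leq0$, the representation $\rH^i(\cY_n,\mathcal G)$ has rank at most $0$. It is therefore equal to its $N_e$-coinvariants. The second bound then shows that restriction to $\cY_e$ is an isomorphism
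$$\rH^i(\cY_n,\mathcal G)\simeq\rH^i(\cY_{n-1},\langle\xi\rangle)\qquad(i\leq0).$$
This gives the last two assertions. The sheaf $\mathcal L:=\cK_a[1]\otimes\langle\xi_a^{-1}\rangle$ and its inverse reduce to $\Lambda$. So they have sections whose product is $1$, and $\mathcal L$ is trivial. This completes the induction.

Let $n\geq2$. The group $\GG$ acts on $\rH^0(\cY_n,\mathcal L)$ by a character, which factors through $\det$. By \eqref{detmap}, we have $\cK_a\simeq\langle\xi\rangle[-1]$ equivariantly for some $\xi$. Over $\cY_e$, the element $m(t)$ acts on $\langle\xi\rangle$ by $\xi(t)$. Lemma \ref{Kreduces} gives $\xi=\epsilon^{-1}$. The case $n=1$ follows by restriction from $n=2$, and the formula for $\cT$ follows from Lemma \ref{gauss}.
\end{proof}

\subsection{The Siegel-Weil formula}

We write $Y^i_n:=\rH^i_c(\tY_n)$, a representation of $\GG\times E^\times$. We denote the action of $t\in E^\times$ by $[t]$.

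\begin{prop}\label{recursion}
Let $n\geq2$. As representations of $\rU(\VV_0)\times E^\times$, we have $\FJ_a(Y^i_n)\simeq Y^{i-1}_{n-1}\otimes\epsilon$. There is a long exact sequence
$$\cdots\to Y^{i-2}_{n-1}\otimes\nu\to(Y^i_n)_{N_e}\to Y^i_{n-1}\to Y^{i-1}_{n-1}\otimes\nu\to\cdots$$
where the middle map is the restriction to $\tY_e$. For $t\in F^\times$, the element $m(t)$ acts on $Y^i_{n-1}$ like $[t]$, and on $Y^{i-2}_{n-1}\otimes\nu$ like $\epsilon^{2n}(t)[t]^{-1}$.
\end{prop}

\begin{proof}
We apply the exact functors of coinvariants to the excision triangle for $\tY_e\subset\tY$, and we use \eqref{projection} and Proposition \ref{K}. It remains to compute the action of $m(t)$. It acts on $\det L$ by $t$ on $\cY_e$, and by $t^{-1}$ on $\cU_e$. On $\cU_e$ it also acts on the invertible sheaf $\cT$ of $\cY_{n-1}$ by a scalar, which may be computed at one point. It multiplies $Z_e$ by $t^2$, which contributes $\nu(t)$. It multiplies $\rH^0(L_0^\dagger)=\rH^0(\cO(1/h))\times E^{n-1-h}$ by $t$, which contributes $\nu(t)^{n-1}$.
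\end{proof}

\begin{prop}\label{purityY}
The group $Y^i_n$ is zero unless $1\leq i\leq2n$. It is pure of weight $i$ if $i>n$, and of weight $i-1$ if $i\leq n$. It has rank at most $2n-i$. If $1<i<2n$, it has no non-zero subquotient of rank $0$.
\end{prop}

\begin{proof}
For $n=1$ this follows from \eqref{disc} and \eqref{n=1}. Let $n\geq2$. By induction, the eigencharacters of $m(F^\times)$ on $(Y^i_n)_{N_e}$ are among $\epsilon^w$ and $\epsilon^{2n-2-w'}$, where $w$ and $w'$ are the weights of $Y^i_{n-1}$ and $Y^{i-2}_{n-1}$. The trivial character can only occur if $i=1$ or $i=2n$. Since $m(F^\times)\subset\mathrm{SU}(\VV)$, for the other values of $i$ a subquotient of $Y^i_n$ which is killed by all the $\FJ_a$ is zero. We apply this to $Y^i_n$, and to the images of the operators $[t]-\epsilon^k(t)$, where $t\in F^\times$ and $k$ is the expected weight. The vanishing and the purity then follow from $\FJ_a(Y^i_n)=Y^{i-1}_{n-1}\otimes\epsilon$.

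If $i=1$ or $2n$, all the $\FJ_a(Y^i_n)$ vanish, so $\mathrm{SU}(\VV)$ acts trivially. The long exact sequence gives
\begin{equation}\label{extreme}
Y^1_n\simeq Y^1_{n-1},\qquad Y^{2n}_n\simeq Y^{2n-2}_{n-1}\otimes\nu.
\end{equation}
Lastly, if $T$ has dimension $r>2n-i$, then $\FJ_T(Y^i_n)=Y^{i-r}_{n-r}\otimes\epsilon^r=0$.
\end{proof}

\begin{lem}\label{surjection}
For $n<i<2n$ and $a\in F^\times$, there is a $\GG\times E^\times$-equivariant surjection $\omega_{\VV,a}\otimes Y^i_n\otimes\epsilon\to Y^{i+1}_n$.
\end{lem}

\begin{proof}
We apply Proposition \ref{recursion} to $\VV^+$. The restriction $Y^{i+1}_{n+1}\to Y^{i+1}_n$ is surjective, because $Y^{i+1}_n$ has weight $i+1$ whereas $Y^i_n\otimes\nu$ has weight $i+2$. The special unitary group of $Ee^+\oplus Ee^-$ is $\mathrm{SL}_2(F)$, and it commutes with $\GG$. By Frobenius reciprocity we obtain an equivariant map
$$Y^{i+1}_{n+1}\to I\otimes Y^{i+1}_n,$$
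where $I$ is the representation of $\mathrm{SL}_2(F)$ induced from the character $\epsilon^{i+1}$ of a Borel subgroup. The normalized inducing character has absolute value $|\cdot|_F^i$ with $i\geq2$, so $I$ is irreducible. The image is thus of the form $I\otimes M$. Evaluating at $1$ shows that $M=Y^{i+1}_n$. We conclude by taking $(Z,\psi_a)$-coinvariants, since $I_{Z,\psi_a}$ is a line.
\end{proof}

\begin{proof}[Proof of Theorem D]
We prove at the same time that $R_\chi(W)$ is irreducible. The case $j=0$ follows from \eqref{n=1}, \eqref{extreme} and (W1). Here $\mathrm{SU}(\VV)$ acts trivially for $n\geq2$, hence also for $n=1$ by \eqref{extreme}.

Let $1\leq j<n$. The group $E^\times/F^\times$ is compact. By purity, $Y^{2n-j}_n$ is the direct sum of its eigenspaces for the characters $\chi\nu^{n-j/2}$ with $\chi\in\Xi_j$. Let $Y$ be one of them. By Proposition \ref{recursion} and the case $j=0$, for every $T$ of dimension $j$ we have
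\begin{equation}\label{topFJ}
\FJ_T(Y)\simeq R_{\chi\chi_0^j}(0),
\end{equation}
which is a line. There are two classes of such $T$. By repeated use of the last assertion of Proposition \ref{purityY}, every non-zero subquotient of $Y$ has non-zero $\FJ_T$ for one of them at least. So $Y$ has length at most $2$.

Let $Y'$ be the contragredient of $Y$, twisted by the involution of M{\oe}glin-Vign\'eras-Waldspurger (\cite{MVW} Chapter 4). It has the same constituents as $Y$. Applying Lemma \ref{surjection} $j$ times, we obtain for every $W$ a non-zero map from $\omega_{\VV,W}\otimes Y$ to a character of $\GG$. The involution takes a Weil representation to its conjugate. Hence for every $W$ there is a non-zero $\GG$-map $\omega_{\VV,W,\chi'}\to Y'$, for some $\chi'\in\Xi_j$. Let $\pi_W$ be its image. By (W3), $\FJ_T(\pi_W)=0$ when $T\not\simeq W$. By \eqref{topFJ}, $\pi_W$ is then irreducible and $\FJ_W(\pi_W)\neq0$. Thus $Y'$, and consequently $Y$, is the direct sum of the two representations $\pi_W$. Comparing \eqref{topFJ} with (W3) gives $\chi'=\chi$.

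For $T\simeq W$, the module $\FJ_T(\omega_{\VV,W,\chi})$ is the regular representation of $\rU(T)$. Since $\FJ_T$ is exact, it embeds $\Hom_\GG(\omega_{\VV,W,\chi},\pi_W)$ into the space of $\rU(T)$-maps from this regular representation to a line. So this space of homomorphisms is a line, and $\pi_W$ is a quotient of the $\lambda$-coinvariants of $\omega_{\VV,W,\chi}$ for some character $\lambda$ of $\rU(W)$.

We claim that $\lambda$ is trivial. Suppose first that $j=1$. A central element $z\in\GG$ acts on $\tY$ like $[z^n]$, hence on $Y$ by $\chi(z)^n$. By (W1) we get $\lambda=1$. In general, write $W=T\oplus W_1$ with $W_1$ a line. Applying $\FJ_T$ and the case $j=1$, we see that $\lambda$ is trivial on $\rU(W_1)$. These subgroups generate $\rU(W)$, whence the claim.

We now have a surjection $R_\chi(W)\to\pi_W$. By (W3) and induction on $j$, the module $\FJ_a(R_\chi(W))$ is irreducible if $W$ represents $a$, and zero otherwise. In the first case $\FJ_a(\pi_W)\neq0$. So the kernel of the surjection is killed by every $\FJ_a$, and $\mathrm{SU}(\VV)$ acts trivially on it. It is zero by (W4).
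\end{proof}

\section{The abelian part of the cohomology of the Rapoport-Zink tower}

Let $\VV=V\oplus(-V')$ be any decomposition. We say that a representation of $\rU(V)\times\rU(V')\times E^\times$ has \textbf{total rank} at most $s$ if it has a finite filtration such that, on each quotient, the ranks for $\rU(V)$ and for $\rU(V')$ add up to at most $s$.

\begin{prop}\label{open}
The representation $\rH^i_c(\tY(V,V'))$ is mixed of weights at most $i$, and it has total rank at most $2(2n-i)$. Its part of weight $i$ is zero if $i\leq n$. If $i>n$, this part is the intersection of the kernels of the restrictions $Y^i_n\to\rH^i_c(\tY_e)$, where $e$ runs over the isotropic vectors of $V$ and of $V'$.
\end{prop}

\begin{proof}
We argue by induction on $n$. Let $\partial$ be the complement of $\tY(V,V')$ in $\tY$. We stratify it by the dimensions $a$ and $b$ of $A=\rH^0(L)\cap V$ and $B=\rH^0(L)\cap V'$. These functions are upper semicontinuous, since the sets of isotropic subspaces are compact. The stratum $\partial^{a,b}$ maps to the profinite set of pairs $(A,B)$. The fiber is $\tY(A^\perp/A,B^\perp/B)\subset\tY_{n-a-b}$, with orthogonals taken in $V$ and $V'$. The groups $N_A$ and $N_B$ act trivially on it. Hence
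$$\rH^k_c(\partial^{a,b})=\Ind_{P_A\times P_B}^{\rU(V)\times\rU(V')}\rH^k_c(\tY(A^\perp/A,B^\perp/B)).$$
By induction, this is mixed of weights at most $k$. By Lemma \ref{rankind}, for $k=i-1$ it has total rank at most
$$2\big(2(n-a-b)-i+1\big)+2(a+b)\leq2(2n-i),$$
because $a+b\geq1$. The first assertion follows from Proposition \ref{purityY} and the exact sequence
$$\rH^{i-1}_c(\partial)\to\rH^i_c(\tY(V,V'))\to Y^i_n\to\rH^i_c(\partial).$$
The sequence also shows that the part of weight $i$ is zero for $i\leq n$, and that it is the kernel of the last map for $i>n$.

Let $\partial'$ be the space of pairs $(Ee,y)$, with $Ee$ an isotropic line of $V$ or of $V'$ and $y\in\tY_e$. The projection $q:\partial'\to\partial$ is proper. On the fiber of $\partial^{a,b}$ at $(A,B)$, the cone of $\Lambda\to q_*\Lambda$ is the constant sheaf with value $C^\infty(\mathbb P(A)\sqcup\mathbb P(B))/\Lambda$. So the cohomology of this cone in degree $i-1$ has weights at most $i-1$. It follows that $\rH^i_c(\partial)\to\rH^i_c(\partial')$ is injective in weight $i$. By (S2), a class on $\partial'$ vanishes if and only if it vanishes on every $\tY_e$.
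\end{proof}

From now on $\dim V=\dim V'=n$, and we write $\sH^i:=\rH^i_c(\cM_\infty)$.

\begin{proof}[Proof of Theorem B]
By \eqref{disc} and \eqref{product}, there is an exact sequence
\begin{equation}\label{leray}
0\to(\sH^{i,\mathrm{ab}}/\mathsf N\sH^{i,\mathrm{ab}})\otimes\nu\to\rH^{i+2}_c(\tY(V,V'))\to\mathrm{Ker}(\mathsf N\,|\,\sH^{i+1,\mathrm{ab}})\to0.
\end{equation}
It is equivariant, provided that the action of $g\in G$ on the outer terms is multiplied by that of $\det g\in E^\times$. Thus $\sH^{i,\mathrm{ab}}/\mathsf N\sH^{i,\mathrm{ab}}$ has weights at most $i$.

For an open pro-$p$ subgroup $K\subset G$, the $J$-module $(\sH^i)^K$ is finitely generated by \cite{FS} IX.3.1. So $\mathsf N$ is nilpotent on it. Since $\mathsf N$ lowers weights by $2$, the space $\sH^{i,\mathrm{ab}}$ has weights at most $i$, and its part of weight $i$ is the same as that of its quotient by $\mathsf N$. This holds for all $i$, so the last term of \eqref{leray} has weights at most $i+1$. Therefore the part of weight $i$ of $\sH^{i,\mathrm{ab}}$, twisted by $\nu$, is the part of weight $i+2$ of the middle term.

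We apply Proposition \ref{open} in degree $i+2$. We get zero if $i<n-1$. Otherwise $i+2=2n-j$ with $j<n$, and $Y^{i+2}_n$ is given by Theorem D. By Proposition \ref{recursion}, the restriction to $\tY_e$ factors through $(Y^{i+2}_n)_{N_e}$. On this Jacquet module, $m(F^\times)$ acts by $\epsilon^j$ on the kernel of the restriction, and by $\epsilon^{2n-j}$ on its image. So the conditions of Proposition \ref{open} are exactly those which define $\mathcal R^\circ_\chi(W)$. The change of action of $G$ in \eqref{leray} accounts for the twist by $\chi^{-1}\circ\det$.
\end{proof}

\begin{corol}\label{rankbound}
If $\pi\otimes\rho$ is an irreducible $G\times J$-subquotient of $\sH^{2(n-1)-j,\mathrm{ab}}$, then $\pi$ or $\rho$ has rank at most $j$.
\end{corol}

\begin{proof}
As $\mathsf N$ is nilpotent at each finite level, $\pi\otimes\rho$ occurs in the quotient by $\mathsf N$. By \eqref{leray} and Proposition \ref{open}, the two ranks add up to at most $2j$.
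\end{proof}

\begin{proof}[Proof of Corollary C]
By \cite{Mul} Section 4.1, the inertia acts trivially on $\rH^i_c(\cM_\infty/K_0)$, and Frobenius acts semisimply with eigenvalues $(-p)^w$ for $w\geq i$. So this group lies in $\sH^{i,\mathrm{ab}}$, and it has weight $i$ by Theorem B. The only unramified element of $\Xi_j$ is $\chi_0^j$.
\end{proof}

\begin{rk}
Let $\sigma$ be an irreducible representation of $\rU(W)$ with $j<n$, whose theta lifts $\pi$ to $G$ and $\rho$ to $J$ are non-zero. Then $\pi\otimes\rho^\vee$ is a quotient of $\mathcal R_\chi(W)$. The quotient $\mathcal R_\chi(W)/\mathcal R^\circ_\chi(W)$ embeds in representations induced from stabilizers of isotropic lines, with normalized exponent $\frac{n+1-j}{2}$. Suppose that neither this exponent nor its opposite occurs in the cuspidal supports of $\pi$ and $\rho$. Theorem B then shows that $\pi\otimes\rho^\vee\otimes\chi\nu^{n-1-j/2}$ is a quotient of $\sH^{2(n-1)-j}$.
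\end{rk}

\section{The cohomology of degree $2(n-1)-j$ for $j<\tm$}

We put $\beta(n):=2(n-1)-\lfloor\frac{n-1}{2}\rfloor$, so that Theorem A concerns the degrees $i>\beta(n)$. Note that
$$\beta(n-2r)=\beta(n)-3r.$$
In view of Theorem B, we must show that for $i>\beta(n)$ the group $\sH^i$ is equal to its abelian part, and that it is pure.

\subsection{Jacquet modules of the cohomology}

In the next proposition, $V$ and $V'$ may have different dimensions. Let $A\subset V$ be isotropic of dimension $r$, and write $V=A\oplus V_0\oplus A^*$. Now $N_A$ denotes the unipotent radical in $\rU(V)$. If $V'$ has an isotropic subspace $B$ of dimension $r$, we put $V'_0:=B^\perp/B$. The superscript ``cusp'' denotes the supercuspidal direct summand for the action of $\mathrm{GL}(A)$. For $r=1$ it is the whole space.

Let $\mathcal Z$ be the space of pairs $(L_0,\bar u)$, with $L_0\in\cY(V_0,V')$ and $\bar u:A^*\to Q_{L_0}$ an injective linear map. As in Section 1.3, the cone of $\bar u:A^*_\cO\to C_{L_0}$ defines a map from $\mathcal Z$ to $\Div$ or to the classifying stack of $D^\times$. Let $\mathsf Z^i$ be the cohomology of the $!$-direct image of $\Lambda$.

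\begin{prop}\label{jacquet}
There is a long exact sequence
$$\cdots\to(\mathsf Z^i)^{\mathrm{cusp}}\to\sH^i(V,V')_{N_A}^{\mathrm{cusp}}\to\Ind_{P_B}^{\rU(V')}\Big(C_c^\infty(\mathrm{GL}_r(E))^{\mathrm{cusp}}\otimes\sH^{i-2r}(V_0,V'_0)\otimes\kappa\Big)\to\cdots$$
where the action of $\mathrm{GL}(A)$ on the outer terms is twisted by the modulus character of $P_A$. Here $\kappa=\Lambda(-r)$ if $\dim V=\dim V'$, and $\kappa$ is a character of $D^\times$ otherwise. The last term is zero if $B$ does not exist.
\end{prop}

\begin{proof}
We have $\cY(V,V')\subset\cU_A$. Let $L\in\cU_A$ correspond to $(L_0,u)$ as in Lemma \ref{reduction}. Since $L^\dagger/A_\cO=L_0^\dagger$, the cone of $V_\cO\to L^\dagger$ is also the cone of $(A^*\oplus V_0)_\cO\to L_0^\dagger$. In particular, $\rH^0(L)\cap V=0$ if and only if $A^*\oplus V_0\to\rH^0(L_0^\dagger)$ is injective.

Put $B:=\rH^0(L_0)\cap V'$, of dimension $b$. We write $L_0=B_\cO\oplus L_1$, so that $L_0^\dagger=B^*_\cO\oplus L_1^\dagger$ and $u=(u_1,u_2)$. A vector of $V'$ lies in $L$ if and only if it lies in $B$ and is orthogonal to $u(A^*)$. Thus $L\in\cY(V,V')$ if and only if the following conditions hold:
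\begin{enumerate}[label={--},noitemsep]
\item the map $u_1:A^*\to B^*$ is surjective,
\item the Lagrangian $L_1$ lies in $\cY(V_0,B^\perp/B)$,
\item the induced map $\bar u_2:A^*\to Q_{L_1}$ is injective on $A_1^*:=\mathrm{Ker}(u_1)$.
\end{enumerate}
In this case $C_L$ is the cone of $(A_1^*)_\cO\to C_{L_1}$. The group $N_A$ acts freely on $\cY(V,V')$, and the quotient classifies the data $(B,L_1,u_1,\bar u_2)$. By (S2), this quotient computes the Jacquet module. We stratify it by $b$.

The open stratum $b=0$ is $\mathcal Z$. On the closed stratum $b=r$, the map $u_1$ is an isomorphism, $\bar u_2$ is an arbitrary point of $Q_{L_1}^r$, and $C_L=C_{L_1}$. By (S3) it contributes the last term of the sequence.

For $0<b<r$, the cohomology of the stratum is induced from the stabilizer of $A_1^*$, a proper parabolic subgroup of $\mathrm{GL}(A)$. Its unipotent radical fixes $B$, $L_1$, $u_1$ and the restriction of $\bar u_2$ to $A_1^*$. The remaining part of $\bar u_2$ varies in a torsor under $Q_{L_1}^b$, on which this radical acts by translations. By (S3) it acts trivially on the cohomology. So the cohomology of the stratum is parabolically induced, and it has no supercuspidal part.
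\end{proof}

Assume that $\dim V=\dim V'$. Then $C_{L_0}\simeq\cO(1/r)$ by Lemma \ref{cone}. The space $\mathrm{LT}$ of injective maps $A^*_\cO\to\cO(1/r)$, fibered over $\Div$, is the Lubin-Tate tower of height $r$ at infinite level. The space $\mathcal Z$ is its twist by the $D^\times$-torsor over $\cY(V_0,V')$.

By \cite{HT} and \cite{Mie}, the supercuspidal part $\mathsf E$ of the cohomology of the Lubin-Tate tower lies in degree $r-1$, and it realizes the local Langlands and Jacquet-Langlands correspondences. In particular $\mathsf E=\mathsf E^{(r)}$. As a representation of $D^\times$, it is compactly induced from $\cO_D^\times$, hence projective. Therefore
\begin{equation}\label{openterm}
(\mathsf Z^i)^{\mathrm{cusp}}=\sH^{i-r+1}(V_0,V')\otimes_{D^\times}\mathsf E.
\end{equation}
For a representation $M$ of $D^\times$, let $M^{\mathrm{sc}}$ be its summand in the Bernstein blocks whose Jacquet-Langlands transfer is supercuspidal. Each block of $D^\times$ is equivalent to the category of modules over $\Lambda[X^{\pm1}]$. So \eqref{openterm} vanishes if and only if $\sH^{i-r+1}(V_0,V')^{\mathrm{sc}}=0$.

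When $r=1$ we have $\mathrm{LT}=\DD$, and for $t\in F^\times$ the element $m(t)$ acts on it by multiplication by $t$. On $\mathsf E$, this deck transformation is inverse to the action $[t]$ of $t$ through $W_E$, by the normalization \eqref{disc}. The modulus character is $\nu^{n-1}$. Hence
\begin{equation}\label{mt}
m(t)\text{ acts on the first term of Proposition \ref{jacquet} like }\epsilon^{2(n-1)}(t)[t]^{-1}.
\end{equation}

\subsection{Supercuspidal representations and $p$-adic uniformization}

The following is the only place where we use a Shimura variety.

\begin{prop}\label{cuspidal}
Let $n\geq3$ and $i>\beta(n)$. No irreducible subquotient of $\sH^i$ under $J$, or under $G$, is supercuspidal.
\end{prop}

\begin{proof}
By symmetry it is enough to treat $J$. Let $d=n-1$ and let $s$ be the Witt index of $V$, so that $d+s\leq\beta(n)$. We choose an imaginary quadratic field in which $p$ is inert. We choose a division algebra with involution over it, whose similitude group is $\mathrm{GU}(V)$ at $p$ and $\mathrm{GU}(1,n-1)$ at infinity, see \cite{Clo} Section 2. Let $\mathrm{Sh}$ be the associated Shimura variety over $\mathbb C_p$, seen as an adic space, at a small level which is pro-$p$ at $p$. It is proper and smooth of dimension $d$. Let $\mathrm{Sh}^b$ be the open tube over the basic locus.

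At infinite level at $p$ we have the Hodge-Tate map $\pi_{\mathrm{HT}}:\mathrm{Sh}_\infty\to\mathbb P(V\otimes_E\mathbb C_p)$, see \cite{Sch15} and \cite{CS}. The complement of $\mathrm{Sh}^b_\infty$ is $\pi_{\mathrm{HT}}^{-1}(\Sigma)$, where $\Sigma$ is the closed and generalizing set of lines along which the modification of $V_\cO$ is not semistable. For such a line, the part of positive slopes of the modified bundle is isotropic, and it meets $V_\cO$ in a subsheaf of colength at most $1$. This subsheaf must have degree $0$, so it is $A_\cO$ for an isotropic $A\subset V$, and the line lies in $A\otimes_E\mathbb C_p$. Hence the spectral space $\Sigma$ has Krull dimension at most $s-1$. By \cite{Sche}, it has cohomological dimension at most $s-1$.

The projective space has a basis of open subsets whose preimages under $\pi_{\mathrm{HT}}$ are limits of affinoids of dimension $d$ at finite level (\cite{Sch15} Theorem IV.1.1). Let $\mathcal L$ be a local system of finite $\mathbb Z_\ell$-modules on $\mathrm{Sh}$. The cohomology of $\mathcal L$ on such an affinoid vanishes above degree $d$, by \cite{BM} Theorem 7.3. So the higher direct images of $\mathcal L$ to the topological space underlying the projective space vanish above degree $d$. It follows that $\rH^k(\pi_{\mathrm{HT}}^{-1}(\Sigma),\mathcal L)=0$ for $k\geq d+s$. Taking invariants, we get $\rH^k_c(\mathrm{Sh}^b,\mathcal L)\simeq\rH^k(\mathrm{Sh},\mathcal L)$ for $k>d+s$. By Poincar\'e duality and passage to the limit, we obtain
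$$\rH^j(\mathrm{Sh},\mathcal L_\xi)\simeq\rH^j(\mathrm{Sh}^b,\mathcal L_\xi)\qquad(j<d-s)$$
for the $\Lambda$-local system attached to any algebraic representation $\xi$. We take $\xi$ of regular highest weight. The left-hand side then vanishes for $j\neq d$, by Matsushima's formula and \cite{VZ}.

Let $K\subset G$ be a small open subgroup, cut out by the level at $p$. By $p$-adic uniformization (\cite{RZ} Chapter 6) and Remark \ref{similitudes}, the space $\mathrm{Sh}^b$ has an open and closed subspace $\Gamma\backslash\cM_\infty/K$. Here $\Gamma\subset J$ is a cocompact lattice, which shrinks to $\{1\}$ with the level away from $p$. By \cite{Far} Section 4.5 (see also \cite{Han}), the cohomology of $\mathcal L_\xi$ on this subspace is
$$\mathrm{RHom}_J\big(\RG_c(\cM_\infty/K),\Ind_\Gamma^J\xi\big)[-2d].$$
Let $\rho$ be an irreducible supercuspidal representation of $J$. The center of $J$ is compact, so $\rho$ is projective and injective. The Poincar\'e series of a matrix coefficient of $\rho$ is non-zero when $\Gamma$ is small enough. Then $\rho$ is a summand of $\Ind_\Gamma^J\xi$, and $\Hom_J((\sH^{2d-j})^K,\rho)$ is a summand of $\rH^j(\mathrm{Sh}^b,\mathcal L_\xi)$. It thus vanishes as soon as $2d-j>d+s$.
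\end{proof}

\subsection{Proof of Theorem A}

\begin{prop}\label{abelian}
If $i>\beta(n)$ and $r\geq2$, then $(\sH^i)^{(r)}=0$.
\end{prop}

\begin{proof}
We argue by induction on $n$, for both orderings of $V$ and $V'$. For $n\leq2$ we have $\beta(n)=2(n-1)$ and there is nothing to prove. Let $n\geq3$, and assume that $(\sH^i)^{(r)}$ has an irreducible subquotient $\pi\otimes\rho$.

By Proposition \ref{cuspidal}, $\pi$ is not supercuspidal. So $\pi_{N_A}^{\mathrm{cusp}}\neq0$ for some isotropic $A\subset V$, of dimension $r_1\geq1$. We take the part $(\cdot)^{(r)}$ of the sequence of Proposition \ref{jacquet}. The last term vanishes by induction, since $i-2r_1>\beta(n-2r_1)$. By \eqref{openterm}, the first term vanishes unless $r_1=r$. Hence $r_1=r$. By symmetry, $\rho_{N_{A'}}^{\mathrm{cusp}}\neq0$ for an isotropic $A'\subset V'$ of the same dimension $r$. Now $\rho$ is a subquotient of \eqref{openterm}. With $k:=i-r+1$, we deduce that
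\begin{equation}\label{nonzero}
\big(\sH^k(V_0,V')^{\mathrm{sc}}\big)_{N_{A'}}^{\mathrm{cusp}}\neq0.
\end{equation}

We compute this space by applying Proposition \ref{jacquet} to the pair $(V',V_0)$ and to $A'$. Exchanging the two spaces only replaces the stable bundle of rank $r$ by its conjugate dual, which preserves the summand $(\cdot)^{\mathrm{sc}}$. Put $n_0:=n-2r=\dim V_0=\dim V'_0$. We show that both outer terms vanish.

\emph{The last term.} It is built from $\sH^{k-2r}(V_{00},V'_0)^{\mathrm{sc}}$, where $V_{00}$ is obtained from $V_0$ by removing $r$ hyperbolic planes, if this is possible. By \eqref{openterm}, it is enough to show that the first term of Proposition \ref{jacquet} for the pair $(V_0,V'_0)$ vanishes in degree $i-2r$. This term is equal to its part $(\cdot)^{(r)}$. Its two neighbours in the long exact sequence are built from the cohomology in degree $i-2r$ of the tower in $n_0$ variables, and in degree $i-4r-1$ of the tower in $n_0-2r$ variables. We have $i-2r>\beta(n_0)$ and $i-4r-1>\beta(n_0-2r)$. So their parts $(\cdot)^{(r)}$ vanish by induction.

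\emph{The first term.} The space $\mathcal Z$ classifies $L_0\in\cY(V'_0,V_0)$, together with a surjection $A'^*_\cO\to C_{L_0}$ whose kernel has no sections. Here $C_{L_0}$ is torsion of length $1$, so the kernel is isomorphic to $\cO(-1/r)$. We trivialize the kernel, and we forget the identification of the cokernel with $C_{L_0}$. This shows that the $D^\times$-torsor over $\mathcal Z$ is a $\mathbb G_m$-torsor over the fiber product, above $\Div$, of $\cY(V'_0,V_0)$ and of the space of injections $\cO(-1/r)\to A'^*_\cO$. By duality, the latter is again a Lubin-Tate tower. The supercuspidal part of the cohomology of the fiber product is thus
$$\RG\big(\Div,\sH(V'_0,V_0)\otimes\mathsf E\big)[1-r].$$
Only $\sH(V'_0,V_0)^{(r)}$ contributes, because the other summands give no inertia invariants. By induction and (S4), this complex lies in degrees at most $\beta(n_0)+r+1$. By the Gysin triangle of the $\mathbb G_m$-torsor, $(\mathsf Z^k)^{\mathrm{cusp}}=0$ for $k>\beta(n_0)+r+3$. But $r\geq2$, so that
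$$k\geq\beta(n)-r+2=\beta(n_0)+2r+2>\beta(n_0)+r+3.$$

Both terms vanish, which contradicts \eqref{nonzero}.
\end{proof}

\begin{prop}\label{pure}
If $i>\beta(n)$, then $\sH^i$ is equal to its part of weight $i$.
\end{prop}

\begin{proof}
We argue again by induction on $n$. Write $i=2(n-1)-j$ with $j<\tm$. By Proposition \ref{abelian} and Theorem B, $\sH^i$ is the direct sum of its parts of weight $w\leq i$. Assume that the part $\Pi$ of some weight $w<i$ has an irreducible subquotient $\pi\otimes\rho$. By Corollary \ref{rankbound} and by symmetry, we may assume that $\pi$ has rank $r\leq j$. The Witt index of $V$ is at least $\tm$, so it exceeds $r$. By Lemma \ref{exponent}, $\epsilon^r$ is an eigencharacter of $m(F^\times)$ on $\pi_{N_e}$.

We apply Proposition \ref{jacquet} with $A=Ee$. The last term is built from $\sH^{i-2}(V_0,V'_0)(-1)$. It has weight $i$ by induction, since $i-2>\beta(n-2)$. So $\Pi_{N_e}$ is a quotient of the first term. By \eqref{mt}, its only eigencharacter is $\epsilon^{2(n-1)-w}$. We conclude that $r=2(n-1)-w>j$, a contradiction.
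\end{proof}

Theorem A now follows from Theorem B and Propositions \ref{abelian} and \ref{pure}. The monodromy operator vanishes on $\sH^i$ because it lowers weights. \qed

\end{document}
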